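# Optimal Rounding of Almost-Perfect Bisections, and a Separation of Max Bisection from Max Cut

Claude

*Autonomous unpublished manuscript*

## Abstract

Raghavendra and Tan used the Lasserre hierarchy to obtain two guarantees for Max Bisection: an approximation ratio of 0.85, since raised to 0.8776, and a bisection of value $1-O(\sqrt\varepsilon)$ whenever one of value $1-\varepsilon$ exists. We replace the second guarantee by the best possible one, and prove a new limit on the first.

- For every sufficiently small $\varepsilon$, given a graph with a bisection of value $1-\varepsilon$, we find one of value $1-u(\varepsilon)-\delta$ in time $n^{\mathrm{poly}(1/\delta)}$. The function $u$ is explicit, and
$$u(\varepsilon)=\tfrac2\pi\varepsilon^{1/2}+\left(\tfrac12-\tfrac2{3\pi}\right)\varepsilon^{3/2}-\tfrac2\pi\varepsilon^2+O(\varepsilon^{5/2}).$$
- For each such $\varepsilon$, achieving $1-u(\varepsilon)+\delta$ is Unique Games hard.
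- It is Unique Games hard to approximate Max Bisection within some constant strictly below the Goemans–Williamson constant. Under the Unique Games Conjecture, this refutes a conjecture of Austrin, Benabbas and Georgiou.

None of the proofs is computer-assisted.

## 1 Introduction

In Max Bisection, the vertices of an edge-weighted graph must be split into two equal halves. The goal is to maximize the *value* of the split, which is the fraction of the edge weight that it cuts. Dropping the balance requirement gives Max Cut.

The approximability of Max Cut is well understood. Hyperplane rounding [GW95] has ratio $\alpha_{GW}\approx0.87856$. On graphs of value $1-\varepsilon$ with $\varepsilon$ small, it leaves uncut a fraction
$$\tfrac1\pi\arccos(1-2\varepsilon)=\tfrac2\pi\varepsilon^{1/2}+\tfrac1{3\pi}\varepsilon^{3/2}+O(\varepsilon^{5/2}).\tag{1.1}$$
Both guarantees are exactly optimal under the Unique Games Conjecture [KKMO07, MOO10]. Neither has had an exact counterpart for Max Bisection.

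**Algorithms.** A line of work from Frieze and Jerrum [FJ97] to Feige and Langberg [FL06] brought the ratio for Max Bisection to about 0.70. For graphs of value $1-\varepsilon$, Guruswami et al. [GMR+11] achieved $1-O(\varepsilon^{1/3}\log(1/\varepsilon))$. Raghavendra and Tan [RT12] showed how to remove global correlation from a Lasserre solution by conditioning. Their main theorem gives ratio $0.85-\delta$ and value $1-O(\sqrt\varepsilon)-\delta$ in time $n^{\mathrm{poly}(1/\delta)}$. Austrin, Benabbas and Georgiou [ABG16] raised the ratio to 0.8776, and conjectured that every ratio below $\alpha_{GW}$ is achievable.

**Hardness.** The best known bounds are those inherited from Max Cut. Austrin and Stanković [AS19] proved stronger bounds for other cardinality constraints, but their bound for bisections is again $\alpha_{GW}$. Brakensiek, Huang, Potechin and Zwick [BHPZ25] gave a computer-assisted integrality gap of 0.87853 for uncorrelated solutions of the basic SDP. By [RT12] this yields a dictatorship test, but such tests are not known to imply hardness in the presence of a global constraint. Whether Max Bisection is harder than Max Cut was left open.

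### 1.1 Our Results

Let $\Phi$ be the standard normal distribution function and let $\tau(m)=\Phi^{-1}(\frac{1+m}2)$. For $0<a\le1$ and $|m|\le1$, define
$$U(a,m)=\frac2\pi\arctan\sqrt a+\int_0^m\left(2\Phi\!\left(\frac{\tau(y)}{\sqrt a}\right)-1\right)dy,\tag{1.2}$$
and put
$$B(A)=\max_{0<a\le1}\frac{U(a,(1-2A)a)-A}{a},\qquad u(\varepsilon)=\min_{0<A\le1/2}\big(A+\varepsilon B(A)\big).$$

**Theorem 1.1.** *There is an absolute constant $\varepsilon_0>0$ with the following property. For all $\varepsilon\in(0,\varepsilon_0]$ and $\delta>0$, there is a randomized algorithm running in time $n^{\mathrm{poly}(1/\delta)}$ which, given a graph with a bisection of value at least $1-\varepsilon$, outputs a bisection of expected value at least $1-u(\varepsilon)-\delta$.*

The bound of [RT12] was known to be optimal only up to a constant factor. Theorem 1.1 is exactly optimal.

**Theorem 1.2.** *For all $\varepsilon\in(0,\varepsilon_0]$ and $\delta>0$, it is Unique Games hard to distinguish graphs with a bisection of value at least $1-\varepsilon$ from graphs in which every bisection has value at most $1-u(\varepsilon)+\delta$.*

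Comparing the expansion of $u$ (Lemma 4.1) with (1.1), the balance constraint costs $(\frac12-\frac1\pi+o(1))\varepsilon^{3/2}$. The bias-preserving rounding of [RT12] does not attain $u$: on certain edges of SDP value $1-\varepsilon$ it fails with probability $U(\varepsilon,\varepsilon)=u(\varepsilon)+(\frac2\pi+o(1))\varepsilon^2$.

Theorem 1.2 does not separate the approximation ratios of the two problems, because the worst case of Max Cut occurs at $\varepsilon\approx0.155$. A second construction does.

**Theorem 1.3.** *There is a constant $\alpha<\alpha_{GW}$ such that it is Unique Games hard to approximate Max Bisection within a factor $\alpha$.*

We do not compute $\varepsilon_0$ or $\alpha$, and we do not improve the worst-case ratio 0.8776. A proof of the Unique Games Conjecture has recently been announced [Ope26]. We do not use it, but it would turn Theorems 1.2 and 1.3 into NP-hardness results.

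## 2 Overview of Techniques

**Stars.** Our hard instances consist of a long-code graph and a disjoint star. The intended cut of the long-code graph is unbalanced, and the leaves of the star make up the difference. A bisection that reproduces only a fraction $c$ of the intended imbalance cuts only a fraction $(1+c)/2$ of the star. The balance constraint thus becomes a convex reward for imbalance. By convexity, the reward can be bounded separately at each vertex of a Unique Games instance, so no expansion assumption is needed.

**The optimal rounding.** We scale all SDP biases by $c=1-2A$. This helps on edges whose endpoints have small biases. It hurts on star edges, whose endpoints have biases $\pm1$, so we undo the scaling at one of the two extremes. Both scaling and boosting come from [ABG16]. Our contribution is a choice for which the worst edges can be identified exactly. They are the star edges and the edges used in [AKS11, AS19], and combining these two kinds gives a matching hard instance.

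**Rigidity of hyperplane rounding.** Beyond the random direction orthogonal to the biases, hyperplane rounding has one parameter: a standard Gaussian $z$ that multiplies every bias. We build a Max Cut instance of ratio essentially $\alpha_{GW}$ whose near-optimal solutions all have this form, with $z$ arbitrary. Such a solution reproduces a fraction of about $\sqrt{2/\pi}\,|z|$ of the imbalance. The mean of this fraction is $2/\pi\approx0.637$, whereas ratio $\alpha_{GW}$ on the star requires $2\alpha_{GW}-1\approx0.757$.

A solution is free to choose a large $z$. To prevent it from gaining by this, we perturb the edge weights so as to add Hermite polynomials in $z$ to the value. Degrees 2, 4 and 6 suffice to make every $z$ lose.

## 3 Preliminaries

**Configurations.** A *configuration* is a triple $(b,b',q)=(\mathbb Ex,\mathbb Ex',\mathbb Exx')$, where $x,x'$ are $\pm1$ random variables. It satisfies $|b+b'|\le1+q$. Its *biases* are $b,b'$, and its *correlation* is
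$$\rho=\frac{q-bb'}{\sqrt{(1-b^2)(1-b'^2)}},$$
taken to be $0$ if the denominator vanishes.

**Thresholded Gaussians.** Let $\phi=\Phi'$. For standard Gaussians $g,g'$ with correlation $\rho$, put
$$\Lambda_\rho(m,m')=\Pr\big[\operatorname{sgn}(g+\tau(m))=\operatorname{sgn}(g'+\tau(m'))\big].$$
The two signs have means $m$ and $m'$. The configuration $(a,a,2a-1)$ has correlation $\rho=-\frac{1-a}{1+a}$, and for this $\rho$ we have $\Lambda_\rho(m,m)=U(a,m)$. Indeed, the two sides agree at $m=0$ by Sheppard's formula, and both have derivative $U_m(a,m)=2\Phi(\tau(m)/\sqrt a)-1$ in $m$. In particular, $U(a,\cdot)$ is even and convex.

**Uncorrelated SDP solutions.** We use the Lasserre hierarchy only through the following strengthening of the framework of [RT12].

**Theorem 3.1** ([ABG16, Section 3]). *Given a graph and $\delta>0$, one can compute in time $n^{\mathrm{poly}(1/\delta)}$ numbers $b_i$ with $\sum_ib_i=0$, and a configuration $(b_i,b_j,q_{ij})$ for every edge, such that $\mathbb E_{ij}\frac{1-q_{ij}}2\ge\mathrm{opt}-\delta$. Given any $m_i\in[-1,1]$ with $\sum_im_i=0$, one can then sample a bisection of expected value at least $1-\mathbb E_{ij}\Lambda_{\rho_{ij}}(m_i,m_j)-\delta$.*

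**Unique Games.** An instance is a bipartite graph with a permutation constraint over a label set $[R]$ on each edge. A problem is *Unique Games hard* if, for some $\gamma'>0$ and every fixed $R$, distinguishing instances of value at least $1-\gamma'$ from instances of value at most $\gamma'$ reduces to it in polynomial time.

**Noise stability.** Write $\mathrm{Inf}_i(f)=\mathbb E\operatorname{Var}_{x_i}f$.

**Theorem 3.2** ([Mos10, Theorem 1.14], for two functions). *Let $\nu$ be a distribution on $\{\pm1\}^2$ with full support and correlation $\rho\le0$. For every $\gamma>0$ there is $\iota>0$ such that, for all $R$ and all $f,f':\{\pm1\}^R\to[-1,1]$ whose influences under the respective marginals are at most $\iota$,*
$$\mathbb E_{(x,x')\sim\nu^R}\frac{1-f(x)f'(x')}2\le1-\Lambda_\rho(\mathbb Ef,\mathbb Ef')+\gamma.$$

Let $T_\rho$ be the Gaussian noise operator. A *half-plane* is a function $\operatorname{sgn}\langle\ell,\cdot\rangle$ on $\mathbb R^2$ with $|\ell|=1$.

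**Theorem 3.3** ([Bor85]; equality case [MN15]). *Let $0<\rho<1$. Among functions $f:\mathbb R^2\to[-1,1]$ of Gaussian mean zero, the maximizers of $\langle f,T_\rho f\rangle$ are exactly the half-planes.*

This is usually stated for $\pm1$-valued functions. The form above follows because the functional is weakly continuous and strictly convex, so its maximizers exist and are $\pm1$-valued.

## 4 Rounding Scheme for Almost-Perfect Bisections

### 4.1 The Curve

The maximum defining $B(A)$ is attained, since $U(a,ca)\to0$ as $a\to0$ uniformly in $c\in[0,1]$. For the same reason $B$ is continuous. Taking $a=1$ shows that $B\ge0$.

**Lemma 4.1.** *As $A\to0$, we have $B(A)=\frac1{\pi^2A}+O(A)$, and every maximizer $a$ is $\Theta(A^2)$. As $\varepsilon\to0$, every minimizer $A$ in the definition of $u(\varepsilon)$ is $O(\sqrt\varepsilon)$, and*
$$u(\varepsilon)=\tfrac2\pi\varepsilon^{1/2}+\left(\tfrac12-\tfrac2{3\pi}\right)\varepsilon^{3/2}-\tfrac2\pi\varepsilon^2+O(\varepsilon^{5/2}).$$

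*Proof.* Let $c=1-2A$ and $\kappa=\frac{c^2}2-\frac2{3\pi}$. Expanding (1.2) gives $U(a,ca)=\frac2\pi\sqrt a+\kappa a^{3/2}+O(a^{5/2})$ uniformly. With $y=a^{-1/2}\ge1$ and $y_0=1/(\pi A)$,
$$\frac{U(a,ca)-A}a=\frac1{\pi^2A}-A(y-y_0)^2+\frac\kappa y+O(y^{-3}).$$
A maximizer therefore has $A(y-y_0)^2=O(1)$, so $y=\Theta(1/A)$. Then $\kappa/y=\pi\kappa A+O(A^2|y-y_0|)$, and maximizing over $y$ gives $B(A)=\frac1{\pi^2A}+\pi\kappa A+O(A^3)$.

Since $B(A)\to\infty$ as $A\to0$, the minimum defining $u$ is attained. Let $A_1=\sqrt\varepsilon/\pi$. A minimizer satisfies $A\le A_1+\varepsilon B(A_1)=O(\sqrt\varepsilon)$, and in this range
$$A+\varepsilon B(A)=\tfrac2\pi\sqrt\varepsilon+\frac{(A-A_1)^2}A+\varepsilon\pi\kappa A+O(\varepsilon^{5/2}).$$
The third term differs from its value at $A_1$ by $O(\varepsilon|A-A_1|)$. Hence the minimum is within $O(\varepsilon^{5/2})$ of the value at $A_1$, which is the stated expansion. ∎

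### 4.2 Rounding Scheme

The scheme uses an absolute constant $\beta<1$, which is fixed in Appendix A.

> **Algorithm 4.2.** *Input:* a graph and a parameter $A$.
>
> 1. Compute the biases $b_i$ of Theorem 3.1. Let $c=1-2A$.
> 2. Let $S_+=\sum_{b_i>\beta}b_i$ and $S_-=\sum_{b_i<-\beta}|b_i|$. Choose $c_+,c_-\in[c,1]$ with $\max(c_+,c_-)=1$ and $(c_+-c)S_+=(c_--c)S_-$.
> 3. Set $m_i=c_+b_i$ if $b_i>\beta$, set $m_i=c_-b_i$ if $b_i<-\beta$, and set $m_i=cb_i$ otherwise.
> 4. Round with the means $m_i$, using Theorem 3.1.

Step 2 is always possible: give slope 1 to the side with the smaller sum and solve for the other slope. It ensures that $\sum_im_i=c\sum_ib_i=0$.

### 4.3 Analysis of the Cut Value

The analysis rests on one inequality for a single edge, proved in Appendix A.

**Lemma 4.3.** *There are absolute constants $\beta<1$ and $A_0>0$ such that, for $0<A\le A_0$, every edge satisfies*
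$$\Lambda_{\rho_{ij}}(m_i,m_j)\le A+B(A)\cdot\frac{1+q_{ij}}2.$$

### 4.4 Wrapping Up

**Proof of Theorem 1.1.** We may assume that $\delta^2\le\varepsilon_0$. We may also assume that $\varepsilon\ge\delta^2$, since otherwise running the algorithm with $\delta^2$ in place of $\varepsilon$ loses only $u(\delta^2)=O(\delta)$.

Let $A$ attain $u(\varepsilon)$. By Lemma 4.1, $A\le A_0$ if $\varepsilon_0$ is small, and $B(A)\le u(\varepsilon)/\varepsilon=O(1/\delta)$. Run Algorithm 4.2, applying Theorem 3.1 with accuracy $\delta^2$. By Lemma 4.3, the expected uncut weight is at most
$$A+B(A)(\varepsilon+\delta^2)+\delta^2=u(\varepsilon)+O(\delta).$$
Rescaling $\delta$ finishes the proof. ∎

## 5 Hardness from Blueprints with a Star

We adapt the term *blueprint* from [BHPZ25]. Apart from the star, the reduction below is the usual biased long-code reduction [KKMO07, Aus10].

**Definition 5.1.** A *blueprint with a star* consists of

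- a finite measure $w$ on configurations with $\rho\le0$,
- a finite measure $p$ on biases with $\int b\,dp=1$, and
- a number $\lambda>0$.

All biases must lie in a compact subinterval of $(-1,1)$. For measurable $m:(-1,1)\to[-1,1]$, put
$$\mathrm{val}(m)=\int\big(1-\Lambda_\rho(m(b),m(b'))\big)\,dw+\frac\lambda2\left(1+\left|\int m\,dp\right|\right).$$
Define $\mathsf{Comp}=\lambda+\int\frac{1-q}2\,dw$ and $\mathsf{Sound}=\sup_m\mathrm{val}(m)$.

**Theorem 5.2.** *Fix a blueprint with a star and $\delta>0$. For graphs of total edge weight $\lambda+\int dw$, it is Unique Games hard to distinguish whether some bisection cuts weight at least $\mathsf{Comp}-\delta$, or every bisection cuts weight at most $\mathsf{Sound}+\delta$.*

*Proof.* We first make the blueprint finite. Describe configurations by $(b,b',\rho)$ and multiply every $\rho$ by a number slightly below 1. This mixes each distribution on $\{\pm1\}^2$ with a product distribution, so all atoms become uniformly positive. Then round $b,b',\rho$ to a fine grid and renormalize $p$.

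A function on the grid pulls back to a step function, and $\Lambda$ is uniformly continuous. These changes therefore move $\mathsf{Comp}$, and increase $\mathsf{Sound}$, by arbitrarily little. So assume that the set $\mathcal B$ of biases is finite, and that there are finitely many configurations, each of full support. Let $\gamma>0$ be small. Implied constants below depend only on the blueprint.

**Construction.** Take a Unique Games instance, and sample its vertices as endpoints of a random edge. Create a node $(v_1,b,x)$ for every right vertex $v_1$, every $b\in\mathcal B$ and every $x\in\{\pm1\}^R$. Its weight is $W=\Pr[v_1]\,p(b)\,\mu_b^R(x)$, where $\mu_b$ is the distribution on $\{\pm1\}$ with mean $b$. Edges of total weight $\int dw$ are generated as follows.

1. Pick a left vertex $v$, two independent neighbors $v_1,v_2$, and a configuration $(b,b',q)$ according to $w$.
2. Draw $(x,x')$ coordinatewise from the configuration. Resample each coordinate of each string from its marginal, independently with probability $\gamma$.
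3. Permute $x$ and $x'$ by the constraints on $vv_1$ and $vv_2$. Join $(v_1,b,x)$ to $(v_2,b',x')$.

Add a *hub* of weight 0 and a *leaf* of weight 1, joined by an edge of weight $\lambda$.

To remove the node weights, replace each node by a cloud of vertices whose size is an even integer in $[MW+1/\gamma,\,MW+1/\gamma+2]$. Choose $M$ polynomially large, so that the excesses over $MW$ sum to at most $\gamma M$. Spread each edge evenly over the pairs of distinct vertices in the corresponding clouds. The resulting graph has at least $M$ vertices.

**Completeness.** Suppose that a labeling $\sigma$ satisfies a $1-\gamma$ fraction of the constraints. Assign $x_{\sigma(v_1)}$ to $(v_1,b,x)$, assign $+1$ to the hub, and assign $-1$ to the leaf. This cuts weight at least $\mathsf{Comp}-O(\gamma)$. Its $W$-weighted sum is $\int b\,dp-1=0$, so the two sides differ by at most $\gamma M$ vertices. Moving a random subset of the larger side gives a bisection at expected cost $O(\gamma)$.

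**Soundness.** Given a bisection, let $F\in[-1,1]$ denote its average on each cloud. Let $\tilde F_{v_1,b}$ be $F(v_1,b,\cdot)$ averaged over the resampling of step 2. Let $f_{v,b}$ be the average of the suitably permuted $\tilde F_{v_1,b}$ over the neighbors $v_1$ of $v$, and put $m_v(b)=\mathbb Ef_{v,b}$.

Balance gives $\left|F(\mathrm{leaf})+\mathbb E_v\int m_v\,dp\right|\le\gamma$. The star contributes at most $\frac\lambda2(1+|F(\mathrm{leaf})|)$. By the triangle inequality, the total weight cut is at most
$$\mathbb E_v\left[\int\mathbb E\,\frac{1-f_{v,b}(x)f_{v,b'}(x')}2\,dw+\frac\lambda2\left(1+\left|\int m_v\,dp\right|\right)\right]+O(\gamma).$$

Take $\iota$ small enough for Theorem 3.2 to apply to all our configurations. Call $v$ *bad* if some $f_{v,b}$ has an influence exceeding $\iota$. If $v$ is not bad, the bracket is at most $\mathrm{val}(m_v)+O(\gamma)$. So it suffices to show that at most a $\gamma$ fraction of the $v$ are bad.

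Suppose otherwise, and label each bad $v$ by an influential coordinate. By convexity of influences, for at least an $\iota/2$ fraction of its neighbors $v_1$, the matching coordinate has influence at least $\iota/2$ in some $\tilde F_{v_1,b}$. The influences of $\tilde F_{v_1,b}$ sum to at most $1/\gamma$, so each $v_1$ has at most $2|\mathcal B|/(\gamma\iota)$ such coordinates. Labeling $v_1$ by a random one satisfies at least a $\gamma^2\iota^2/(4|\mathcal B|)$ fraction of the constraints in expectation. This bound does not depend on $R$, so it is impossible when the Unique Games value is small enough. ∎

**Proof of Theorem 1.2.** Let $A$ attain $u(\varepsilon)$ and let $c=1-2A$. By Lemma 4.1, $A$ is an interior minimizer, and the maximizers $a$ defining $B(A)$ lie in $(0,1)$.

By Danskin's theorem, the one-sided derivatives of $A+\varepsilon B(A)$ are the largest and smallest values of $1-\varepsilon/a-2\varepsilon U_m(a,ca)$ over these maximizers. So this expression has mean zero under some distribution $\nu$ on at most two maximizers. Give the configuration $(a,a,2a-1)$ the weight $w(a)=\nu(a)\varepsilon/a$, and set
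$$\lambda=1-\sum_aw(a)=2\sum_aw(a)\,a\,U_m(a,ca)>0,\qquad p(a)=\frac{2w(a)U_m(a,ca)}\lambda.$$
This is a blueprint with a star. Its total weight is 1, and $\mathsf{Comp}=1-\sum_aw(a)a=1-\varepsilon$. Since $U(a,\cdot)$ is even and convex, every $m$ satisfies
$$\begin{aligned}
1-\mathrm{val}(m)&\ge\sum_aw(a)\big[U(a,|m(a)|)-|m(a)|\,U_m(a,ca)\big]+\frac\lambda2\\
&\ge\sum_aw(a)\big[U(a,ca)-ca\,U_m(a,ca)\big]+\frac\lambda2\\
&=\sum_aw(a)\big(A+aB(A)\big)+\lambda A\;=\;u(\varepsilon).
\end{aligned}$$
Now apply Theorem 5.2. To absorb its loss in completeness, start from a slightly smaller $\varepsilon$. This is harmless because $u$ is concave, and hence continuous. ∎

## 6 Separating Max Bisection from Max Cut

Let $\theta\approx2.331$ be the angle at which $\theta/\pi=\alpha_{GW}\frac{1-\cos\theta}2$, and let $\rho_*=-\cos\theta\approx0.689$. The only numerical facts we need about these constants are $\frac12<\rho_*<\frac1{\sqrt2}$ and $\alpha_{GW}>0.87$.

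Fix unit vectors $e_1,e_2\in\mathbb R^2$ at angle $\theta$. Let $\xi,\zeta$ be independent standard Gaussian vectors in $\mathbb R^2$, and put
$$X=(\langle\xi,e_1\rangle,\langle\zeta,e_1\rangle),\qquad Y=(\langle\xi,e_2\rangle,\langle\zeta,e_2\rangle).$$
Then $X,Y$ are standard Gaussian vectors with correlation $-\rho_*$. For $f:\mathbb R^2\to[-1,1]$ and a half-plane $h$, define
$$\mathrm{cut}_f=\frac{1-f(X)f(Y)}2,\qquad N(f,h)=\langle h-f,T_{\rho_*}h\rangle\ge0.$$

We need a robust form of Borell's theorem. Dimension-free forms are known [MN15, Eld15]. The next lemma is a planar version with linear dependence on $N$, and is proved in Appendix B.

**Lemma 6.1.** *There is $c_1>0$ such that for every $f:\mathbb R^2\to[-1,1]$ there is a half-plane $h$ for which, with $N=N(f,h)$:*

1. *$\mathbb E\,\mathrm{cut}_f\le\theta/\pi-c_1N$.*
2. *$\mathbb E|f-h|=O(\sqrt N)$.*
3. *If $\Delta(\xi,\zeta)$ is unchanged when one orthogonal map is applied to both arguments, then $|\mathbb E[\Delta\cdot(\mathrm{cut}_f-\theta/\pi)]|\le5\|\Delta\|_\infty N$.*

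### 6.1 A Penalty for Large Imbalance

Let $\mathcal D=\{y\in\mathbb R^2:\langle y,e_1\rangle\langle y,e_2\rangle<0\}$. It consists of two opposite wedges of angle $\theta$. For a bounded function $Q$ supported on the unit disk, put
$$V_Q(k,s)=\mathbb E_\xi\Big[Q(\xi)\,\Pr\big[\mathcal N(k\xi,\,I-s\xi\xi^{\mathsf T})\in\mathcal D\big]\Big],$$
with $k=\pm\infty$ understood as a limit. Let $\mathrm{He}_j$ denote the monic Hermite polynomials.

**Lemma 6.2.** *For $j\in\{2,4,6\}$ there is a bounded $Q_j$, supported on the unit disk and of Gaussian mean zero, such that $V_{Q_j}(k,0)>0$ for $0<|k|\le\infty$, and*
$$V_{Q_j}(k,r^2)=r^j\,\mathrm{He}_j(k/r)+O\big((|k|+r)^{j+1}\big)\quad\text{as }k,r\to0.$$

*Proof.* Measure the polar angle $\omega$ from the axis of $\mathcal D$, and let $Q=\cos(j\omega)\mathbf 1_{|\xi|\le1}$. The angular mean of $\mathbf 1_{\mathcal D}\cos(j\omega)$ is $d_j=\frac{2\sin(j\theta/2)}{\pi j}$. It is nonzero because $2\pi/3<\theta<\pi$.

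The density of $\mathcal N(k\xi,I)$ relative to $\mathcal N(0,I)$ is $\exp(k\langle\xi,\zeta\rangle-k^2|\xi|^2/2)$. Integrating over the angles of $\xi$ and $\zeta$ gives
$$V_Q(k,0)=d_j\,\mathbb E\Big[\mathbf 1_{|\xi|\le1}\,e^{-k^2|\xi|^2/2}\,I_j(k|\xi||\zeta|)\Big],\qquad I_j(t)=\sum_{i\ge0}\frac{(t/2)^{j+2i}}{i!\,(i+j)!}.$$
Also $V_Q(\pm\infty,0)=d_j\Pr[|\xi|\le1]$. So a constant multiple $Q_j$ of $Q$ has the required positivity and satisfies $V_{Q_j}(k,0)=k^j+O(k^{j+2})$.

The function $V=V_{Q_j}$ is smooth near the origin. It satisfies $\partial_sV=-\frac12\partial_k^2V$, since the Gaussian density does, as its Fourier transform shows. Hence $\partial_k^i\partial_s^lV(0,0)$ vanishes when $i+2l<j$, and equals $(-\frac12)^lj!$ when $i+2l=j$. At $s=r^2$, the Taylor terms with $i+2l=j$ sum to $r^j\mathrm{He}_j(k/r)$. ∎

For small $r>0$, define
$$Q=-\frac{\sqrt{2/\pi}}{108}\big(Q_6+3r^2Q_4+48r^4Q_2\big).$$
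Let $p$ be the image of the Gaussian measure on $[0,1]$ under $a\mapsto ra$, scaled so that $\int b\,dp=1$. Its total mass is $O(1/r)$. Put
$$\mu(k)=\left|\int\Big(2\Phi\Big(\frac{kb/r}{\sqrt{1-b^2}}\Big)-1\Big)\,dp(b)\right|.$$

**Lemma 6.3.** *If $r$ is small enough, then $V_Q(k,r^2)+r^6\mu(k)\le0.74\,r^6$ for all $k\in[-\infty,\infty]$.*

*Proof.* Let $z=|k|/r$. Since $2\Phi(t)-1\le\sqrt{2/\pi}\,t$ for $t\ge0$, we have $\mu(k)\le\sqrt{2/\pi}\,z\,(1+O(r^2))$. Moreover,
$$\mathrm{He}_6(z)+3\mathrm{He}_4(z)+48\mathrm{He}_2(z)=z^6-12z^4+75z^2-54=108z-98+\Pi(z),$$
where
$$\Pi(z)=(z-1)^2(z-2)^2(z^2+6z+11)\ge0.$$
For $|k|\le k_0$, Lemma 6.2 therefore gives
$$r^{-6}V_Q(k,r^2)+\mu(k)\le\sqrt{\tfrac2\pi}\cdot\frac{98-\Pi(z)}{108}+O\big((k_0+r)(1+z)^6\big).$$
Now $(1+z)^6=O(1+\Pi(z))$ and $\sqrt{2/\pi}\cdot\frac{98}{108}<0.725$. So the right side is at most $0.74$ when the constant $k_0$ and $r$ are small.

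For $|k|\ge k_0$, the function $V_{Q_6}(k,0)$ is bounded below by a positive constant. Changing $s$ from $0$ to $r^2$ moves the Gaussian by $O(r^2)$ in total variation, uniformly in $k$. Hence $V_Q(k,r^2)\le-\Omega(1)$, while $r^6\mu(k)=O(r^5)$. ∎

### 6.2 Wrapping Up

**Proof of Theorem 1.3.** Let $L=\log(1/r)$. Call a quantity *negligible* if it is $O(r^C)$ for every $C$. For example, $\Pr[|\xi|>L]=e^{-L^2/2}$ is negligible.

**Construction.** Weight the Gaussian measure of $\xi$ by $(1+r^7Q(\xi))\mathbf 1_{|\xi|\le L}$, and let $w$ be its image under
$$\xi\mapsto\big(r\langle\xi,e_1\rangle,\ r\langle\xi,e_2\rangle,\ \cos\theta\big).$$
For small $r$ the weight is nonnegative. Since $rL\to0$, these triples are configurations with negative correlation. Take $p$ as above and $\lambda=2r^{13}$.

**Completeness.** Since $\mathbb EQ=0$, up to a negligible error we have
$$\alpha_{GW}\cdot\mathsf{Comp}=\theta/\pi+2\alpha_{GW}\,r^{13}.\tag{6.1}$$

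**Soundness.** Given $m$, define
$$f(a,x)=\operatorname{sgn}\big(x+\sqrt{1-r^2a^2}\;\tau(m(ra))\big)$$
for $|a|\le L$, and $f=0$ elsewhere. Take $h$ and $N$ from Lemma 6.1. Write $h(a,x)=\pm\operatorname{sgn}(x+ka)$, where $k=\infty$ stands for $\operatorname{sgn}a$.

For $|\xi|\le L$, the density of $\mathcal N(0,I-r^2\xi\xi^{\mathsf T})$ relative to $\mathcal N(0,I)$ is
$$K(\xi,\zeta)=\frac1{\sqrt{1-r^2|\xi|^2}}\exp\left(-\frac{r^2\langle\xi,\zeta\rangle^2}{2(1-r^2|\xi|^2)}\right)\le2.$$
Set $K=0$ for $|\xi|>L$. Fix $\xi$, with configuration $(b,b',q)$. Under this density, $\langle\zeta,e_1\rangle$ and $\langle\zeta,e_2\rangle$ have variances $1-b^2$ and $1-b'^2$, and covariance $q-bb'$. So the conditional mean of $\mathrm{cut}_f$ is $1-\Lambda_\rho(m(b),m(b'))$, and
$$\mathrm{val}(m)=\mathbb E[K\,\mathrm{cut}_f]+r^7\,\mathbb E[QK\,\mathrm{cut}_f]+r^{13}\left(1+\left|\int m\,dp\right|\right).$$

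For the first term, let $\Delta=(K-1)\mathbf 1_{|\xi|,|\zeta|\le L}$. It is orthogonally invariant, and $\|\Delta\|_\infty=O(r^2L^4)=o(1)$. Both $\mathbb E|K-1-\Delta|$ and $\mathbb E\Delta$ are negligible. Parts 1 and 3 of Lemma 6.1 give
$$\mathbb E[K\,\mathrm{cut}_f]\le\theta/\pi-c_1N/2+\text{negligible}.$$

For the second term, note that $\mathrm{cut}_h$ is the indicator of $\zeta+k\xi\in\mathcal D$. Part 2 gives
$$\mathbb E[QK\,\mathrm{cut}_f]\le V_Q(k,r^2)+O(\sqrt N).$$

For the third term, $m(ra)$ is the mean of $f(a,x)$ over $x\sim\mathcal N(0,1-r^2a^2)$. This law has density at most 2 relative to the standard Gaussian. Replacing $f$ by $h$ and using part 2 again gives
$$\left|\int m\,dp\right|\le\mu(k)+O(\sqrt N/r).$$

Adding the three bounds and applying Lemma 6.3, we obtain, uniformly in $m$,
$$\begin{aligned}\mathrm{val}(m)&\le\theta/\pi+1.74\,r^{13}-c_1N/2+O(r^7\sqrt N)+\text{negligible}\\&\le\theta/\pi+1.74\,r^{13}+O(r^{14}).\end{aligned}$$
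Since $2\alpha_{GW}>1.74$, comparison with (6.1) shows that $\mathsf{Sound}<\alpha_{GW}\cdot\mathsf{Comp}$ for a small fixed $r$. Theorem 5.2 completes the proof. ∎

## References

- [ABG16] P. Austrin, S. Benabbas, K. Georgiou. Better balance by being biased: a 0.8776-approximation for Max Bisection. *ACM Trans. Algorithms* 13(1), 2016. arXiv:1205.0458.
- [AKS11] P. Austrin, S. Khot, M. Safra. Inapproximability of vertex cover and independent set in bounded degree graphs. *Theory of Computing* 7, 2011.
- [AS19] P. Austrin, A. Stanković. Global cardinality constraints make approximating some Max-2-CSPs harder. APPROX 2019. arXiv:1907.04165.
- [Aus10] P. Austrin. Towards sharp inapproximability for any 2-CSP. *SIAM J. Comput.* 39(6), 2010.
- [BHPZ25] J. Brakensiek, N. Huang, A. Potechin, U. Zwick. MAX BISECTION might be harder to approximate than MAX CUT. arXiv:2512.04951.
- [Bor85] C. Borell. Geometric bounds on the Ornstein–Uhlenbeck velocity process. *Z. Wahrsch. Verw. Gebiete* 70, 1985.
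- [Eld15] R. Eldan. A two-sided estimate for the Gaussian noise stability deficit. *Invent. Math.* 201, 2015.
- [FJ97] A. Frieze, M. Jerrum. Improved approximation algorithms for MAX k-CUT and MAX BISECTION. *Algorithmica* 18, 1997.
- [FL06] U. Feige, M. Langberg. The RPR² rounding technique for semidefinite programs. *J. Algorithms* 60, 2006.
- [GMR+11] V. Guruswami, Y. Makarychev, P. Raghavendra, D. Steurer, Y. Zhou. Finding almost-perfect graph bisections. ICS 2011.
- [GW95] M. Goemans, D. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. *J. ACM* 42, 1995.
- [KKMO07] S. Khot, G. Kindler, E. Mossel, R. O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? *SIAM J. Comput.* 37, 2007.
- [MN15] E. Mossel, J. Neeman. Robust optimality of Gaussian noise stability. *J. Eur. Math. Soc.* 17, 2015. arXiv:1210.4126.
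- [MOO10] E. Mossel, R. O'Donnell, K. Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. *Ann. of Math.* 171, 2010.
- [Mos10] E. Mossel. Gaussian bounds for noise correlation of functions. *Geom. Funct. Anal.* 19, 2010. arXiv:math/0703683.
- [Ope26] OpenAI. The Unique Games Theorem. Preprint, September 2026, github.com/openai/math.
- [RT12] P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012. arXiv:1110.1064.

## Appendix A: Analysis of a Single Edge

Fix an edge $ij$. It is convenient to negate one endpoint, so put
$$b=b_i,\quad b'=-b_j,\quad m=m_i,\quad m'=-m_j,\quad\eta=\frac{1+q_{ij}}2,\quad P=\Lambda_{\rho_{ij}}(m_i,m_j).$$
Write $-\rho_{ij}=\cos2\psi$ with $\psi\in[0,\pi/2]$, and let $S=\sqrt{(1-b^2)(1-b'^2)}$. Then $|b-b'|\le2\eta$, and when $S>0$,
$$\eta=\frac{(b-b')^2}{2(1-bb'+S)}+S\sin^2\psi.\tag{A.1}$$
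When $|m|,|m'|<1$, write $\tau(m)=t+d$ and $\tau(m')=t-d$. For independent standard Gaussians $g_1,g_2$,
$$P=\Pr\big[\,|g_1\cos\psi+t|<|g_2\sin\psi+d|\,\big].\tag{A.2}$$

We first identify the worst edge away from the extreme biases.

**Lemma A.1.** *For every $\beta<1$ there is $\eta_0>0$ with the following property. If $|b|,|b'|\le\beta$, $0<\eta\le\eta_0$, $1-\eta_0\le c\le1$ and $(m,m')=(cb,cb')$, then $P\le U(\eta,c\eta)$.*

*Proof.* Write $\eta=s^2$, $b=M+sv$ and $b'=M-sv$, so that $|v|\le s$. By (A.1), $\sin\psi=s\sigma$ and $d=svD$, where
$$\sigma^2=\frac1S\left(1-\frac{2v^2}{1-bb'+S}\right),\qquad D=\frac c2\int_{-1}^1\tau'\big(c(M+ysv)\big)\,dy.$$
Integrating out $g_1$ in (A.2) gives $P=s\,H(M,v,s,c)$, where
$$H=\mathbb E_{Z\sim\mathcal N(vD,\sigma^2)}\left[\frac{|Z|}{\cos\psi}\int_{-1}^1\phi\Big(\frac{t+ys|Z|}{\cos\psi}\Big)\,dy\right].$$
The density of $Z$ depends smoothly on the parameters, so $H$ is smooth near the compact set $\{|M|\le\beta,\ v=s=0,\ c=1\}$. It is even in $M$ and even in $v$. Hence $\partial_MH/M$ and $\partial_vH/v$ extend continuously.

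*Dependence on $M$.* With $\tau=\tau(M)$ and $\phi=\phi(\tau)$,
$$H(M,0,0,1)=\frac2\pi\frac{e^{-\tau^2/2}}{\sqrt{1-M^2}},\qquad\partial_M\log H=\frac M{1-M^2}-\frac\tau{2\phi}.$$
At $M=0$ we get $\partial_M^2\log H=1-\pi/2<0$. For $M>0$, the derivative is negative exactly when $F(\tau)=1-M^2-2M\phi/\tau$ is positive. Using $dM/d\tau=2\phi$, we find
$$F'=\frac{2\phi}{\tau^2}J,\qquad J=M(1-\tau^2)-2\tau\phi,\qquad J'=-2\tau M.$$
Since $J(0)=0$, we have $J<0$ for $\tau>0$. So $F$ decreases to its limit $0$, and is positive.

Thus $\partial_MH/M<0$ on the compact set, and therefore on a neighborhood of it. For small $\eta_0$ this gives $H(M,v,s,c)\le H(0,v,s,c)$.

*Dependence on $v$.* At $M=s=0$ and $c=1$ we have $Z\sim\mathcal N(v\sqrt{\pi/2},\,1-v^2)$, so
$$H=2\phi(0)\,\mathbb E|Z|=\tfrac2\pi\Big(1+\big(\tfrac\pi2-1\big)\tfrac{v^2}2+O(v^4)\Big).$$
Hence $\partial_vH/v>0$ near $(0,0,0,1)$, and $H(0,v,s,c)\le H(0,s,s,c)$.

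The point $M=0$, $v=s$ is the configuration $(b_i,b_j,q_{ij})=(\eta,\eta,2\eta-1)$, for which $P=U(\eta,c\eta)$. ∎

**Proof of Lemma 4.3.** Write $B=B(A)$. We must show that $P\le A+B\eta$. Let $\beta=1-2x_0$, where the small constant $x_0$ is chosen below. The constant $A_0$ is chosen afterwards.

The claim is trivial if $\eta>1/B$, so by Lemma 4.1 we may assume that $\eta=O(A)$. Suppose first that $|b|,|b'|\le\beta$. If $\eta=0$, then $P=0$. Otherwise Lemma A.1 and the definition of $B$ give $P\le U(\eta,c\eta)\le A+B\eta$.

Now suppose that $\max(|b|,|b'|)>\beta$. Then $b,b'$ have the same sign, which we may take to be positive. Put
$$x=\frac{1-b}2,\quad x'=\frac{1-b'}2,\quad p=\frac{1-m}2,\quad p'=\frac{1-m'}2.$$
We have $x,x'\le2x_0$ and $|x-x'|\le\eta$. Also $p\in[x,x+A]$ and $p'\in[x',x'+A]$. Hence $\Delta:=|p-p'|\le A+\eta$.

If both $b$ and $b'$ exceed $\beta$, then $b_i,b_j$ lie at opposite extremes, so one of them receives slope 1. Otherwise one of $x,x'$ is at least $x_0\ge A$. In either case, after possibly exchanging the endpoints, $p\le2x$.

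If $x\le8\eta$, then $P\le p+p'\le\Delta+4x\le A+33\eta$. This suffices because $B$ is large.

So let $x>8\eta$. Then $x'\ge7x/8$ and $S\ge2x$. Let $T\ge T'\ge0$ be the thresholds $\tau(m),\tau(m')$ in decreasing order. We have $1-\Phi(T)\le2x\le4x_0$, so $T$ is large when $x_0$ is small. By (A.1),
$$\sin^2\psi\le\frac\eta{2x}\le\min\left(\frac1{16},\ \frac\eta{1-\Phi(T)}\right).\tag{A.3}$$
The derivative of a bivariate normal distribution function in its correlation is its density. Integrating from correlation 1 gives $P=\Delta+I$, where
$$I=\frac2\pi\int_0^\psi e^{-E(\omega)}\,d\omega\le\sin\psi\cdot\sup_{0<\omega\le\psi}e^{-E(\omega)},$$
$$E(\omega)=\frac{t^2}{2\cos^2\omega}+\frac{d^2}{2\sin^2\omega}=\frac{T^2}2+\frac{(T\cos2\omega-T')^2}{2\sin^22\omega}.$$
Both cases below use $ye^{-y^2/2}\le1$.

*Case $T'\le3T/4$.* By (A.3), $\cos2\omega\ge7/8$, so $T\cos2\omega-T'\ge T/8$. The second form of $E$ gives $I\le16\sin^2\psi\cdot e^{-T^2/2}/T$. By (A.3) and the Gaussian tail estimate $1-\Phi(T)\ge\phi(T)/(2T)$, this is $O(\eta)$ with an absolute constant. Hence $P\le A+O(\eta)\le A+B\eta$.

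*Case $T'>3T/4$.* The second form of $E$ gives $I^2\le\sin^2\psi\,e^{-T^2}$. The first form, with $t\ge T'$, gives $|d|\,I\le\sin^2\psi\,e^{-T'^2/2}$. Also $\Delta=\Phi(T)-\Phi(T')\le|d|\,e^{-T'^2/2}$. By (A.3),
$$\max(I^2,\ I\Delta)\le\eta\cdot\frac{e^{-9T^2/16}}{1-\Phi(T)}\le\frac\eta{30}.$$
The last step holds for small $x_0$, because $9/16>1/2$. Therefore $P^2\le(A+\eta)^2+\eta/10$, and so
$$P\le A+\left(1+\frac1{20A}\right)\eta.$$
Since $B=\frac1{\pi^2A}+O(A)$, this is at most $A+B\eta$ for small $A$. ∎

## Appendix B: Stability of Half-Planes

This appendix proves Lemma 6.1. Write $\rho=\rho_*$, $\sigma=\sqrt{1-\rho^2}$ and $T=T_\rho$. Given a half-plane $h$, use coordinates $(x,y)$ in which $h=\operatorname{sgn}x$. Let $T^x$ be the noise operator acting on $x$ alone.

Put $g=h-f$ and $\Psi=Th=2\Phi(\rho x/\sigma)-1$. Then $|g|\le2$ and $gx\ge0$, so $N=\mathbb E|g\Psi|$.

**Lemma B.1.** *For every $f$ and $h$, we have $\langle g,T^xg\rangle\le4N$ and $\langle|g|,T^x|g|\rangle\le8N$.*

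*Proof.* Write $g=g_+-g_-$, where $g_\pm\ge0$ is supported on $\pm x>0$. Let $x'=\rho x+\sigma z$, with $z$ an independent standard Gaussian. Since $\rho>\frac12$, the event $0<x'<x$ implies $\sigma|z|<\rho x$, which has conditional probability $\Psi(x)$. By the symmetry between $x$ and $x'$,
$$\langle g_+,T^xg_+\rangle=2\,\mathbb E\big[g_+(x,y)\,g_+(x',y)\,\mathbf 1_{0<x'<x}\big]\le4\,\mathbb E[g_+|\Psi|].$$
The same holds for $g_-$. The first claim follows because the cross term is nonpositive. The second follows because $T^x$ is positive semidefinite. ∎

**Proof of Lemma 6.1.** Parts 2 and 3 hold for every half-plane $h$, so we prove them first.

*Part 2.* For $0<s\le1$ we have $|\Psi(x)|=\Omega(s)$ whenever $|x|\ge s$. Hence $\mathbb E|g|=O(s+N/s)$. Since $N\le2$, we may take $s=\sqrt{N/2}$.

*Part 3.* If $h=\operatorname{sgn}\langle\ell,\cdot\rangle$, then $\mathrm{cut}_h$ is the indicator of $\ell_1\xi+\ell_2\zeta\in\mathcal D$. Averaging over rotations gives $\mathbb E[\Delta\cdot(\mathrm{cut}_h-\theta/\pi)]=0$. Next,
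$$2(\mathrm{cut}_f-\mathrm{cut}_h)=g(X)h(Y)+h(X)g(Y)-g(X)g(Y).$$

Write $Y=-\rho X+\sigma Z$. Reflecting both $\xi$ and $\zeta$ in the line through $e_1$ preserves $X$ and $\Delta$, and negates $Z$. So in $\mathbb E[\Delta\,g(X)h(Y)]$ we may replace $h(Y)$ by its average over $\pm Z$. This average vanishes unless $\sigma|\langle\ell,Z\rangle|\le\rho|\langle\ell,X\rangle|$, an event of conditional probability $|\Psi|$. The term is therefore at most $\|\Delta\|_\infty N$ in absolute value. The second term is symmetric.

For the last term, comparing Hermite eigenvalues gives $\mathbb E|g(X)g(Y)|\le\langle|g|,T^x|g|\rangle\le8N$. The total is at most $\frac12(1+1+8)\|\Delta\|_\infty N$.

*Part 1.* Replacing $f$ by its odd part leaves every $N(f,h)$ unchanged. It does not decrease $\mathbb E\,\mathrm{cut}_f$, since $T_{-\rho}$ is positive semidefinite on even functions. So let $f$ be odd. Choose $\ell$ along the barycenter $\mathbb E[f(X)X]$, or arbitrarily if the barycenter is zero. The deficit is
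$$\mathrm{def}(f):=\theta/\pi-\mathbb E\,\mathrm{cut}_f=\tfrac12\big(\langle h,Th\rangle-\langle f,Tf\rangle\big)=N-\tfrac12\langle g,Tg\rangle.$$

Let $g_j(x)=\mathbb E_y[g\,y^j]$ for $j=0,1$. Expanding $g$ in Hermite polynomials of $y$ and using Lemma B.1,
$$\langle g,Tg\rangle\le\langle g_0,Tg_0\rangle+\langle g_1,Tg_1\rangle+4\rho^2N.$$
We have $\mathbb Eg_0=0$ because $g$ is odd, and $\mathbb Eg_1=0$ by the choice of $\ell$. Hence
$$\langle g_j,Tg_j\rangle^{1/2}=\sup_{\|\chi\|_2=1}\mathbb E\big[g\,y^j\,G_\chi(x)\big],\qquad G_\chi=T_{\sqrt\rho}\,\chi-(T_{\sqrt\rho}\,\chi)(0).$$

By Cauchy–Schwarz against the Gaussian kernel, $T_{\sqrt\rho}\,\chi$ and its derivative are uniformly bounded on $[-1,1]$. So $G_\chi/\Psi$ is uniformly bounded there. Outside $[-1,1]$, $|\Psi|$ is bounded below, and Gaussian hypercontractivity gives $\|T_{\sqrt\rho}\,\chi\|_{1+1/\rho}\le1$. Thus $\|y^jG_\chi/\Psi\|_{1+1/\rho}=O(1)$. By Hölder's inequality,
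$$\langle g_j,Tg_j\rangle=O\big(\|g\Psi\|_{1+\rho}^2\big)=O\big(N^{2/(1+\rho)}\big).$$
Consequently
$$\mathrm{def}(f)\ge(1-2\rho^2)N-O\big(N^{2/(1+\rho)}\big).$$
Since $\rho<1/\sqrt2$, this proves part 1 whenever $N$ is below some constant $N_0>0$.

It remains to show that $\mathrm{def}(f)$ is bounded away from zero when $N\ge N_0$. Otherwise, after rotating, there is a sequence of odd functions $f_n$ with barycenters on the nonnegative $x$-axis, such that $N(f_n,\operatorname{sgn}x)\ge N_0$ and $\mathrm{def}(f_n)\to0$. Pass to a weak limit $f$. Since $T$ is compact, $\mathrm{def}(f)=0$, so $f$ is a half-plane by Theorem 3.3. Its barycenter forces $f=\operatorname{sgn}x$. Then $N(f_n,\operatorname{sgn}x)\to0$, a contradiction. ∎
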